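\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\e}{\varepsilon}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbN}{\mathbb{N}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbL}{\mathbb{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\tZ}{\widetilde{Z}}
\newcommand{\tT}{\widetilde{T}}
\newcommand{\half}{\tfrac12}

\begin{document}

\title[Exclusion with arbitrary weak asymmetry]
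{Non-simple Exclusion Processes with Arbitrary Weak Asymmetry and the Kardar--Parisi--Zhang Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the height function of a weakly asymmetric exclusion process on the line converges to the Kardar--Parisi--Zhang (KPZ) equation, for every irreducible symmetric hopping law with eight moments, every bounded asymmetry with non-zero drift, and every density. The initial condition may be far from equilibrium, and the step initial condition is included. This confirms a prediction of Dembo and Tsai. Their theorem, and its extension by Yang, require the asymmetry to be tuned to a special one-parameter family. We remove this requirement by multiplying G\"artner's transformation by a corrector, which is built from summable solutions of the Poisson equation for two and three exclusion particles. We also obtain convergence of all moments, and joint convergence under the basic coupling.
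\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

This paper concerns the fluctuations, away from equilibrium, of exclusion processes whose particles may hop over arbitrary distances. Particles live on $\bbL:=\frac12+\bbZ$. We write $\eta_t(y)=1$ if $y$ is occupied at time $t$, and $\eta_t(y)=-1$ if not. Each ordered pair $(y,y')$ of distinct sites carries an independent Poisson clock $Q_t(y,y')$ of rate $q_{y'-y}$. At a ring of this clock a particle moves from $y$ to $y'$, provided that
\[
a_{y\to y'}(\eta):=\tfrac14(1+\eta(y))(1-\eta(y'))
\]
equals $1$. The height function $h_t:\bbZ\to\bbR$ satisfies $h_t(y+\frac12)-h_t(y-\frac12)=\eta_t(y)$. It drops by $2$ at $x$ when a particle crosses $x$ to the right, and rises by $2$ when a particle crosses $x$ to the left. We allow $h_0(0)$ to be any real number.

The rates depend on a parameter $\e\to0$ through
\begin{equation}\label{eq:rates}
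q_{\pm k}=\half r_k\big(1\mp\gamma^\e_k\e^{1/2}\big),\qquad k\in\bbN=\{1,2,\dots\},
\end{equation}
where the $r_k\ge0$ are fixed and sum to $1$. Our standing assumptions are
\begin{gather}
\sum_k k^8r_k<\infty,\qquad \gcd\{k:r_k>0\}=1,\qquad \sup_{k,\e}|\gamma_k^\e|<\infty,\label{eq:assump}\\
\lambda_\e:=\alpha^{-1}\sum_k kr_k\gamma^\e_k\longrightarrow\lambda>0,\qquad\text{where }\alpha:=\sum_kk^2r_k.\label{eq:lambda}
\end{gather}
The case $\lambda<0$ reduces to this one by reflection. Fix a density $\frac{1+u}2$, with $u\in(-1,1)$, and set
\begin{equation}\label{eq:constants}
\theta:=\lambda_\e\e^{1/2},\qquad
v:=\alpha\theta\,\frac{\sinh(\theta u)}{\sinh\theta},\qquad
\nu:=\alpha\theta\,\frac{\cosh\theta-\cosh(\theta u)}{\sinh\theta}.
\end{equation}
G\"artner's transformation \cite{Gar}, its scaled version, and the scaled initial measure are
\begin{gather}
Z_t(x):=\exp\big(-\theta(h_t(x)-ux)+\nu t\big),\label{eq:Z}\\
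\cZ^\e_T(X):=Z_{\e^{-2}T}(\e^{-1}X+v\e^{-2}T),\qquad
\fm^\e:=\e\sum_{x\in\bbZ}Z_0(x)\,\boldsymbol\delta_{\e x}.\notag
\end{gather}
Here $Z_t$ is interpolated linearly and $\boldsymbol\delta_X$ is a unit mass at $X$.

The Cole--Hopf solution of the KPZ equation is, up to a constant factor, the logarithm of the solution of the stochastic heat equation (SHE). The relevant SHE here is
\begin{equation}\label{eq:SHE}
\partial_T\cZ=\tfrac\alpha2\partial_X^2\cZ+\sigma\cZ W,\qquad \sigma^2:=\alpha\lambda^2(1-u^2),
\end{equation}
with $W$ a spacetime white noise. Let $P_T(X):=(2\pi T)^{-1/2}e^{-X^2/2T}$. By the solution started from a measure $\fm$ we mean an adapted field, continuous for $T>0$, such that
\begin{equation}\label{eq:mild}
\cZ_T(X)=\int P_{\alpha T}(X-X')\,\fm(dX')+\sigma\int_0^T\!\!\int P_{\alpha(T-S)}(X-X')\cZ_S(X')\,W(dX'dS),
\end{equation}
and such that, for some $a$, the quantity $T^{1/2}\int e^{-2a|X|}\bbE[\cZ_T(X)^2]dX$ is bounded on bounded time intervals. Iterating \eqref{eq:mild} and using the It\^o isometry shows that such a field equals its chaos series. It is therefore unique, and a measurable function of $(\fm,W)$; see \cite{CD,Wal}. A random $\fm$ is always taken independent of $W$, and is handled by conditioning.

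Bertini and Giacomin \cite{BG} proved that $\cZ^\e$ converges to \eqref{eq:SHE} for nearest neighbor hops and near-equilibrium data, and Amir, Corwin and Quastel \cite{ACQ} treated the step initial condition. Dembo and Tsai \cite{DT} extended both results to hopping range $m\le3$, at $u=0$, under the constraint
\begin{equation}\label{eq:DT}
\gamma^\e_k=\lambda\Big(1+\frac2{r_k}\sum_{k'>k}\frac{k'-k}{k}r_{k'}\Big)+O(\e),\qquad k=1,\dots,m.
\end{equation}
They predicted that neither $m\le 3$ nor \eqref{eq:DT} is needed. The closest later result that we know of is due to Yang \cite{Y1}. For near-equilibrium data, he allows any finite $m$ and relaxes the error in \eqref{eq:DT} to $O(\e^{1/2})$. He also outlines an extension to hopping laws with all moments, leaves the step initial condition aside, and poses the removal of the constraint as a problem. The constraint is severe: it already excludes $r_1=r_2=\frac12$, $\gamma_1=\gamma_2=1$.

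General asymmetries have been treated in equilibrium, where Gon\c calves and Jara \cite{GJ}, combined with Gubinelli and Perkowski \cite{GP}, give convergence of the density field to the stochastic Burgers equation. On the torus, Yang \cite{Y2} transfers equilibrium results to continuous initial data for models whose height functions can be coupled monotonically. In \cite{Y3} he treats speed-change perturbations of order $\e$ of the nearest neighbor model.

Our main result has no constraint of the type \eqref{eq:DT}.

\begin{theorem}\label{thm:main}
Assume \eqref{eq:assump} and \eqref{eq:lambda}, and let $u\in(-1,1)$. Let $h^1,\dots,h^N$ be height functions driven by the same clocks, whose initial values may depend on $\e$ and are independent of the clocks. Let $\cZ^{\e,i}$ and $\fm^{\e,i}$ be the corresponding fields and measures.
\begin{enumerate}
\item[(a)] Suppose that $(\fm^{\e,i})_i$ converges in law to $(\fm^i)_i$ in the vague topology, and that for some $a>0$ the variables $\int e^{-a|X|}\fm^{\e,i}(dX)$ are tight. Then $(\cZ^{\e,i})_i$ converges in law to $(\cZ^i)_i$ in $D([T_0,\infty),C(\bbR)^N)$ for every $T_0>0$. Here $\cZ^i$ is the solution of \eqref{eq:SHE} started from $\fm^i$, and the noise $W$ is the same for all $i$.
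\item[(b)] Suppose that $(\cZ^{\e,i}_0)_i$ converges in law to $(\cZ^i_0)_i$ in $C(\bbR)^N$, and that for some $a>0$ the variables $\sup_Xe^{-a|X|}\cZ_0^{\e,i}(X)$ are tight. Then the conclusion of \textup{(a)} holds with $\fm^i=\cZ^i_0\,dX$ and $T_0=0$.
\end{enumerate}
If the initial conditions are deterministic, then in both cases all joint moments of the variables $\cZ^{\e,i}_T(X)$, $T>0$, converge as well.
\end{theorem}

\begin{remark}
By Kolmogorov's criterion, the near-equilibrium hypotheses of \cite{DT,Y1} imply those of (b). Those papers put a fixed $\lambda$ in the exponent of \eqref{eq:Z}, which amounts to raising $Z$ to the power $\lambda/\lambda_\e\to1$. For nearest neighbor hops and H\"older initial data, the joint convergence is due to Parekh \cite{Par}. We do not claim that eight moments are necessary. The equilibrium results suggest that two should suffice, and we do not prove this.
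\end{remark}

We now describe the method. The approach of \cite{DT} is to match the drift of $Z$ with a discrete Laplacian, up to gradients and terms of order $\e^2$. Two obstructions appear. One is quadratic in $\eta$ and of order $\e$; it forces \eqref{eq:DT}. The other is cubic and of order $\e^{3/2}$; it forces $m\le3$, and is controlled in \cite{Y1} by local equilibrium estimates. We cancel both of them, for every configuration, by passing to
\[
\tZ_t(x)=Z_t(x)\,\big(1-\e\psi_2-\e^{3/2}\psi_3\big)\big(\eta_t(x+\cdot)\big),
\]
where $\psi_2$ and $\psi_3$ are polynomials of degree $2$ and $3$ in infinitely many spins.

The coefficients of $\psi_2$ and $\psi_3$ solve Poisson equations for two and three symmetric exclusion particles, modulo translation. For $\tZ$ to be close to $Z$, these coefficients must be summable. Three ordered particles modulo translation live in a planar wedge of angle $\pi/3$. In this wedge a decaying Neumann harmonic function is $O(|x|^{-3})$, and this is summable in two dimensions. The solvability conditions for the Poisson equations, and the constants \eqref{eq:constants}, come from an exact identity for two-sided Bernoulli measures (Lemma \ref{lem:eigen}).

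Several ingredients are borrowed. Correctors are the classical perturbed test functions of \cite{PSV}. Writing a function as a gradient plus an element in the range of the generator is the basis of Varadhan's non-gradient method \cite[Chapter 7]{KL}, where it is done approximately and in an equilibrium variance norm. Lemma \ref{lem:eigen} is a version, for long hops, of the identity of Rains \cite{Rai} and Emrah, Janjigian and Sepp\"al\"ainen \cite{EJS}; see \cite{LS} for nearest neighbor exclusion. The decay in the wedge is proved by the compactness method of Avellaneda and Lin \cite{AL}. The passage from a discrete SHE to its limit follows the scheme of \cite{BG,DT}.

Because the cancellation holds for every configuration, no closeness to equilibrium is needed. In particular we obtain exact limiting statistics. Let $\cZ^*$ solve \eqref{eq:mild} with $\alpha=\sigma=1$ and $\fm=\boldsymbol\delta_0$, and let $\mathscr F(T,X):=\log\cZ^*_T(X)-\log P_T(X)$. The law of $\mathscr F(T,X)$ is computed in \cite[Theorem 1.1]{ACQ}. Put $\beta':=(\lambda^2(1-u^2))^{-1}$ and $\beta:=\beta'^2/\alpha$. At $u=0$ these are the scaling constants predicted in \cite{DT}.

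\begin{theorem}\label{thm:step}
Assume \eqref{eq:assump} and \eqref{eq:lambda}, let $u\in(-1,1)$, and let $h_0(x)=|x|$. With $t=\beta\e^{-2}T$ and $x=\lfloor\beta'\e^{-1}X+vt\rfloor$, the field
\[
-\theta\big(h_t(x)-ux\big)+\nu t-\log(2\lambda\e^{1/2})-\log P_T(X)
\]
converges in law to $\mathscr F(T,X)$, uniformly on compact subsets of $(0,\infty)\times\bbR$.
\end{theorem}

It suffices to prove Theorem \ref{thm:main} for deterministic initial conditions. Indeed, along a subsequence the initial data converge in law jointly with the variables assumed tight. By Skorokhod's representation we may take this convergence to be almost sure, and then condition on the initial data. For deterministic data, the theorem follows from the next two propositions and the uniqueness for \eqref{eq:mild}.

\begin{proposition}\label{prop:tight}
For deterministic data as in Theorem \ref{thm:main}, the fields $\cZ^{\e,i}$ are tight in the stated spaces, and all limit points are continuous. For $T>0$, every moment of $\cZ^{\e,i}_T(X)$ is bounded as $\e\to0$.
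\end{proposition}

\begin{proposition}\label{prop:limit}
For such data, every limit point $(\cZ^i)_i$ consists of the solutions of \eqref{eq:SHE} started from $(\fm^i)_i$, driven by a single white noise.
\end{proposition}

Section \ref{sec:dSHE} constructs the corrector. Section \ref{sec:conv} proves the two propositions, using a replacement lemma that is established in Section \ref{sec:replace}. Theorem \ref{thm:step} is deduced in Section \ref{sec:exact}. Appendix \ref{sec:app} solves the Poisson equations and collects the heat kernel bounds.

\section{Corrected discrete stochastic heat equation}\label{sec:dSHE}

From now on $\delta:=\e^{1/2}$ is small, and $C$ is a constant independent of $\e$ whose value may vary. The letters $x,x'$ denote points of $\bbZ$, and $y,y'$ points of $\bbL$. We write $\nabla\phi(x):=\phi(x+1)-\phi(x)$ and $\Delta\phi(x):=\phi(x+1)+\phi(x-1)-2\phi(x)$.

For finite $A\subset\bbL$ let $\eta_A:=\prod_{y\in A}\eta(y)$ and $\langle A\rangle:=1+\max_{y\in A}|y|$, with $\eta_\emptyset=\langle\emptyset\rangle=1$. For $j\ge0$, let $\cP_{n,j}$ be the space of functions $f=\sum_{|A|\le n}f_A\eta_A$ with
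\[
|f|_j:=\sum_A|f_A|\langle A\rangle^j<\infty .
\]
Then $\sup|f|\le|f|_0$ and $|fg|_j\le|f|_j|g|_j$. For $j>0$, bounded subsets of $\cP_{n,j}$ are equicontinuous on $\{\pm1\}^\bbL$. Let $\pi_z$ be the product measure with mean spin $z$. The \emph{symbol} of $f$ is
\[
\widehat f(z):=\pi_z(f)=\sum_Af_Az^{|A|}.
\]

Let $(\tau_x\eta)(y):=\eta(x+y)$ and $\tau f:=f\circ\tau_1$, and define
\[
Z_t[f](x):=Z_t(x)f(\tau_x\eta_t).
\]
By \eqref{eq:Z}, we have $Z_t[f](x\pm1)=Z_t[U^{\pm1}f](x)$, where
\[
U^{\pm1}f:=e^{\mp\theta(\eta(\pm1/2)-u)}\,\tau^{\pm1}f .
\]
Let $\iota(y,y')$ be $1$ if $y<0<y'$, be $-1$ if $y'<0<y$, and be $0$ otherwise. Let $f^{y,y'}$ be $f$ composed with the exchange of the spins at $y$ and $y'$. Put
\[
J^f_{y,y'}:=a_{y\to y'}\big(e^{2\theta\iota(y,y')}f^{y,y'}-f\big),\qquad
\cL f:=\sum_{y\ne y'}q_{y'-y}J^f_{y,y'} .
\]
A ring of the clock $(y,y')$ changes $Z[f](x)$ by $Z(x)J^f_{y-x,y'-x}(\tau_x\eta)$. Hence, for $f\in\cP_{n,0}$,
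\begin{gather}
dZ_t[f]=Z_t[(\cL+\nu)f]\,dt+dM^f_t,\label{eq:dynkin}\\
dM^f_t(x):=Z_{t-}(x)\sum_{y\ne y'}J^f_{y-x,y'-x}(\tau_x\eta_{t-})\big(dQ_t(y,y')-q_{y'-y}dt\big).\notag
\end{gather}

We compare the drift with a \emph{nearest neighbor} heat operator. Let $D:=\alpha\theta/(2\sinh\theta)$ and $D_\pm:=De^{\pm\theta u}$, so that $v=D_+-D_-$. Set
\begin{align*}
H\phi(x)&:=D_-\big(\phi(x+1)-\phi(x)\big)+D_+\big(\phi(x-1)-\phi(x)\big),\\
\cK&:=\cL+\nu-D_-(U-1)-D_+(U^{-1}-1).
\end{align*}
The drift in \eqref{eq:dynkin} is then $HZ_t[f]+Z_t[\cK f]$. The aim of this section is the following identity.

\begin{proposition}\label{prop:corrector}
There exist $\psi,g_1,g,w$, depending on $\e$ and bounded in $\cP_{5,1/4}$, such that $\widehat g(u)=O(\delta)$, $\widehat w(u)=O(\delta)$, and $f:=1-\delta^2\psi$ satisfies
\begin{equation}\label{eq:identity}
\cK f=\delta(U+U^{-1}-2)g_1+\delta^2(U-1)g+\delta^4w .
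\end{equation}
Consequently $\tZ:=Z[f]=(1+O(\e))Z$ and $M:=M^f$ satisfy
\begin{equation}\label{eq:dSHE}
d\tZ_t=\big(H\tZ_t+\delta\Delta Z_t[g_1]+\delta^2\nabla Z_t[g]+\delta^4Z_t[w]\big)dt+dM_t .
\end{equation}
\end{proposition}

The proof rests on two lemmas. For $z=\tanh\zeta\in(-1,1)$, let $\mu_z$ be the product measure with mean spin $\tanh(\zeta+\theta/2)$ on $y>0$ and $\tanh(\zeta-\theta/2)$ on $y<0$. For $f\in\cP_{n,0}$ we have
\begin{equation}\label{eq:mu-symbol}
|\mu_z(f)-\widehat f(z)|\le C(n)\,\delta\,|f|_0 .
\end{equation}

\begin{lemma}\label{lem:eigen}
For $f\in\cP_{n,0}$ we have $\mu_z(Uf)=\kappa\,\mu_z(f)$ and $\mu_z(\cL f)=\Lambda\,\mu_z(f)$, where
\[
\kappa:=e^{\theta u}\frac{\cosh(\zeta-\theta/2)}{\cosh(\zeta+\theta/2)},\qquad
\Lambda:=\frac12\Big(\sum_{k\ne0}kq_k\Big)\big(\tanh(\zeta+\tfrac\theta2)-\tanh(\zeta-\tfrac\theta2)\big).
\]
These two identities hold for any real $\theta$ in the definitions of $U$, $\cL$ and $\mu_z$. For the choice \eqref{eq:constants} we have in addition $\mu_z(\cK f)=0$.
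\end{lemma}

\begin{proof}
By density we may assume that $f$ is local. Write $c_\pm:=\cosh(\zeta\pm\theta/2)$. The factor $e^{-\theta\eta(1/2)}$ turns the right marginal at the site $\frac12$ into $c_-/c_+$ times the left marginal. Shifting by one site then restores $\mu_z$. This gives the first identity.

An allowed hop $y\to y'$ multiplies the $\mu_z$-weight of a configuration by $e^{2\theta\iota(y,y')}$. A change of variables therefore gives
\[
\mu_z(J^f_{y,y'})=\mu_z\big((a_{y'\to y}-a_{y\to y'})f\big)=\half\mu_z\big((\eta(y')-\eta(y))f\big).
\]
For $f=1$ only pairs on opposite sides of $0$ contribute, and we get $\mu_z(\cL1)=\Lambda$. For general $f$, let $\cL_R$ be the part of $\cL$ with $|y|,|y'|<R$. Then
\[
\mu_z(\cL_Rf)-\mu_z(f)\mu_z(\cL_R1)=\frac12\sum_{|y'|<R}\operatorname{Cov}_{\mu_z}\big(f,\eta(y')\big)\sum_{|y|<R,\,y\neq y'}(q_{y'-y}-q_{y-y'}).
\]
The covariance vanishes for all but finitely many $y'$, and the inner sum tends to $0$ for fixed $y'$. Letting $R\to\infty$ gives the second identity.

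Under \eqref{eq:constants} we have $\sum kq_k=-\alpha\theta$, so $\Lambda=-D\sinh^2\theta/(c_+c_-)$. On the other hand,
\[
D_-(\kappa-1)+D_+(\kappa^{-1}-1)-\nu=D\,\frac{c_+^2+c_-^2-2c_+c_-\cosh\theta}{c_+c_-}=-D\,\frac{\sinh^2\theta}{c_+c_-}.
\]
Thus $\mu_z(\cK f)=0$.
\end{proof}

Next we expand $\cK$ in $\delta$. For $y<y'$ write $k:=y'-y$, $\mathsf e:=\frac12(1-\eta(y)\eta(y'))$ and $\mathsf o:=\frac12(\eta(y)-\eta(y'))$. Combining the hops $y\to y'$ and $y'\to y$ gives
\begin{equation}\label{eq:Lexp}
\cL f=\cS f-\frac\delta2\sum_{y<y'}r_k\gamma^\e_k\,\mathsf o\,(f^{y,y'}-f)+\frac12\sum_{y<0<y'}r_k\big(c^{\mathsf e}_k\,\mathsf e+c^{\mathsf o}_k\,\mathsf o\big)f^{y,y'} .
\end{equation}
Here $\cS f:=\frac12\sum_{y<y'}r_k(f^{y,y'}-f)$ is the generator of the symmetric process, and
\[
c^{\mathsf e}_k:=\cosh2\theta-1-\gamma^\e_k\delta\sinh2\theta,\qquad
c^{\mathsf o}_k:=\sinh2\theta-\gamma^\e_k\delta(\cosh2\theta-1).
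\]
For the rest of this section we freeze $\gamma^\e$ and $\lambda_\e$, and regard $\delta$ as a free variable, with $\theta=\lambda_\e\delta$. Lemma \ref{lem:eigen} holds for each small $\delta$, and all bounds below are uniform in the frozen parameters.

The coefficient $c_k^{\mathsf e}=O(\delta^2)$ is even in $\delta$, and $c_k^{\mathsf o}=2\lambda_\e\delta+O(\delta^3)$ is odd. There are $k$ pairs $y<0<y'$ at distance $k$, and at most $2|A|$ exchanges at distance $k$ change $\eta_A$. So \eqref{eq:assump} and \eqref{eq:Lexp} give, for $0\le j\le7$,
\[
\cK=\cK_0+\delta\cK_1+\delta^2\cK_2+\delta^3\cK_3+O(\delta^4)
\]
as bounded operators $\cP_{n,j}\to\cP_{n+2,j}$. The operator $\cK_1$ raises the degree by at most one, and
\[
\cK_0=\cS-\tfrac\alpha2(\tau+\tau^{-1}-2).
\]
Likewise $U^{\pm1}$ has an expansion as an operator $\cP_{n,j}\to\cP_{n+1,j}$, with leading term $\tau^{\pm1}$.

The second lemma is proved in Appendix \ref{sec:app}.

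\begin{lemma}\label{lem:poisson}
Let $(n,j,j')$ be $(2,5,3)$ or $(3,3,\frac14)$. Every $F\in\cP_{n,j}$ with $\widehat F\equiv0$ can be written as
\[
F=\cK_0\psi+(\tau-1)g,
\]
where $\psi,g\in\cP_{n,j'}$ have no constant term and $|\psi|_{j'}+|g|_{j'}\le C|F|_j$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:corrector}]
We remove the terms of $\cK1$ one order at a time. Call a function even or odd according to its behavior under the reflection $\eta(y)\mapsto\eta(-y)$.

\emph{Order $\delta$.} Since $e^{\theta\eta(y)}=\cosh\theta+\eta(y)\sinh\theta$, we have exactly
\[
\cK1=\cL1+\tfrac{\alpha\theta}2\big(\eta(\half)-\eta(-\half)\big).
\]
By \eqref{eq:Lexp}, $\cK_01=0$, the function $\cK_21$ is even, and
\[
\cK_11=\frac{\lambda_\e}2\Big(\sum_{y<0<y'}r_{y'-y}\big(\eta(y)-\eta(y')\big)+\alpha\big(\eta(\half)-\eta(-\half)\big)\Big)=:\sum_yc(y)\eta(y).
\]
The sequence $c$ is odd, has seven moments, and satisfies $\sum_y yc(y)=0$ by the definition of $\alpha$. Therefore
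\[
g_1:=\sum_y\eta(y)\sum_{y'>y}(y'-y)c(y')=\sum_y\eta(y)\sum_{y'<y}(y-y')c(y')
\]
is odd and bounded in $\cP_{1,5}$. It satisfies $\widehat g_1\equiv0$ and $\cK_11=(\tau+\tau^{-1}-2)g_1$.

\emph{Order $\delta^2$.} It follows that
\begin{gather*}
R_2:=\cK1-\delta(U+U^{-1}-2)g_1=\delta^2F_2+O(\delta^3),\\
F_2:=\cK_21+\lambda_\e\big(\eta(\half)-u\big)\tau g_1-\lambda_\e\big(\eta(-\half)-u\big)\tau^{-1}g_1 .
\end{gather*}
The function $F_2$ is even and bounded in $\cP_{2,5}$. By Lemma \ref{lem:eigen} and \eqref{eq:mu-symbol}, and since $\kappa=1+O(\delta)$,
\[
\mu_z(R_2)=-\delta(\kappa+\kappa^{-1}-2)\mu_z(g_1)=O(\delta^4).
\]
Dividing by $\delta^2$ and letting $\delta\to0$ yields $\widehat F_2\equiv0$. Lemma \ref{lem:poisson} now gives $\psi_2,g_2$, bounded in $\cP_{2,3}$, with $F_2=\cK_0\psi_2+(\tau-1)g_2$.

We claim that $\widehat g_2\equiv0$. For $F\in\cP_{2,1}$ put
\[
F^\sharp(z):=\sum_{A\ne\emptyset}F_A\Big(|A|^{-1}\sum_{y\in A}y\Big)z^{|A|}.
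\]
Since $\tau\eta_A=\eta_{A+1}$, we have $((\tau-1)g_2)^\sharp=\widehat g_2$ and $((\tau+\tau^{-1}-2)\psi_2)^\sharp=0$. Since $\sum_{y\in A,\,y'\notin A}r_{|y'-y|}(y'-y)=0$ for every finite $A$, we have $(\cS\psi_2)^\sharp=0$. Finally $F_2^\sharp=0$, because $F_2$ is even. This proves the claim.

\emph{Order $\delta^3$.} We now have
\[
R_3:=R_2-\delta^2\cK\psi_2-\delta^2(U-1)g_2=\delta^3F_3+O(\delta^4).
\]
Here $F_3$ is bounded in $\cP_{3,3}$, because $R_2$ has degree at most two, and $\cK_1$ and $U$ raise the degree by at most one. By Lemma \ref{lem:eigen} and the claim,
\[
\mu_z(R_3)=\mu_z(R_2)-\delta^2(\kappa-1)\mu_z(g_2)=O(\delta^4).
\]
Hence $\widehat F_3\equiv0$. Lemma \ref{lem:poisson} gives $\psi_3,g_3$, bounded in $\cP_{3,1/4}$, with $F_3=\cK_0\psi_3+(\tau-1)g_3$.

\emph{Order $\delta^4$.} Put $\psi:=\psi_2+\delta\psi_3$, $g:=g_2+\delta g_3$, and
\[
w:=\delta^{-4}\big(R_3-\delta^3\cK\psi_3-\delta^3(U-1)g_3\big).
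\]
Then \eqref{eq:identity} holds, $w$ is bounded in $\cP_{5,1/4}$, and $\widehat g=O(\delta)$. At $z=u$ we have $\kappa=1+O(\delta^3)$. Applying $\mu_u$ to \eqref{eq:identity} thus gives $\delta^4\mu_u(w)=O(\delta^5)$. By \eqref{eq:mu-symbol}, $\widehat w(u)=O(\delta)$.
\end{proof}

\section{Convergence to the SHE}\label{sec:conv}

In this section and the next, the initial conditions are deterministic and satisfy hypothesis (a) of Theorem \ref{thm:main}. Hypothesis (b) implies (a) after $a$ is enlarged. We fix an arbitrary $\tT$, take all microscopic times in $[0,\e^{-2}\tT]$, and write $\|\cdot\|_n$ for the $L^n$ norm over the randomness. We omit the index $i$ when only one process is involved.

Let $p_t$ be the law at time $t$ of the walk that starts at $0$ and jumps by $\pm1$ at rate $D_\pm$, so that $\partial_tp=Hp$. For $t_0\le t$, \eqref{eq:dSHE} gives
\begin{equation}\label{eq:duhamel}
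\begin{split}
\tZ_t={}&p_{t-t_0}*\tZ_{t_0}+\int_{t_0}^tp_{t-s}*dM_s\\
&+\int_{t_0}^t\big(\delta\Delta p_{t-s}*Z_s[g_1]+\delta^2\nabla p_{t-s}*Z_s[g]+\delta^4p_{t-s}*Z_s[w]\big)ds .
\end{split}
\end{equation}
The sums converge because $Z_s(x)\le Z_s(0)e^{2\theta|x|}$ and $p_t$ has Poisson tails. Define
\[
\varsigma_t:=(1+t)^{1/2},\qquad G^b_t(x):=\varsigma_t^{-1}e^{-b|x-vt|/\varsigma_t},\qquad \omega_t(x):=e^{a\e|x-vt|}.
\]
Fix $b:=2a(1+\tT)^{1/2}$, so that $b/\varsigma_t\ge2a\e$. By \eqref{eq:kernel} and $\delta^2\varsigma_t\le C$,
\begin{equation}\label{eq:driftkernel}
p_t\le CG_t^{2b},\qquad \delta|\Delta p_t|+\delta^2|\nabla p_t|+\delta^4p_t\le C\delta(1+t)^{-3/4}G^{2b}_t .
\end{equation}

\subsection{Tightness}

We start with a moment bound for the martingale term.

\begin{lemma}\label{lem:mg}
For $n\ge2$ and deterministic $\phi_s(x)$,
\begin{align*}
\Big\|\int_{t_0}^t\sum_x\phi_s(x)\,dM_s(x)\Big\|_n\le{}& C\Big(\e\int_{t_0}^t\sum_x\phi_s(x)^2\|Z_s(x)\|_n^2\,ds\Big)^{1/2}\\
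&+C\delta\sup_{t_0\le s\le t}\sum_x|\phi_s(x)|\,\|Z_s(x)\|_n .
\end{align*}
\end{lemma}

\begin{proof}
Let $\psi_*(y):=\sum_{A\ni y}|\psi_A|$, so that $\sum_y\psi_*(y)\le C$. Then $|J^f_{y,y+k}|\le\delta\ell_k(y)$, where
\[
\ell_k(y):=C\big(|\iota(y,y+k)|+\delta\psi_*(y)+\delta\psi_*(y+k)\big).
\]
We have $\sup_y\ell_k(y)\le C$ and $\sum_y\ell_k(y)\le C|k|$. Let $\mathsf j_s(y,k)$ be the jump that the integral makes if the clock $(y,y+k)$ rings at time $s$. Then
\[
\|\mathsf j_s(y,k)\|_n\le\delta\sum_x|\phi_s(x)|\,\|Z_s(x)\|_n\,\ell_k(y-x),
\]
and Young's convolution inequality gives
\begin{equation}\label{eq:jumps}
\sum_y\|\mathsf j_s(y,k)\|_n^2\le C\e k^2\sum_x\phi_s(x)^2\|Z_s(x)\|_n^2 .
\end{equation}
Kunita's inequality \cite[Theorem 4.4.23]{App} bounds the $n$-th moment of the integral by
\[
C\,\bbE\Big(\int\sum_{y,k}q_k\,\mathsf j_s(y,k)^2ds\Big)^{n/2}+C\,\bbE\int\sum_{y,k}q_k|\mathsf j_s(y,k)|^nds .
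\]
Let $B_1,B_2$ be the two terms on the right side of the lemma. By \eqref{eq:jumps}, Minkowski's inequality, and $\|\mathsf j_s(y,k)\|_n\le CB_2$, the last display is at most $C(B_1^n+B_1^2B_2^{n-2})$.
\end{proof}

\begin{proposition}\label{prop:moment}
Let $\Phi_t:=G^b_t*Z_0$. For every $n\ge2$ and all small $\e$, we have $\|Z_t(x)\|_n\le C\Phi_t(x)$. Consequently
\begin{equation}\label{eq:moment}
\|Z_t(x)\|_n\le C(\e^2t)^{-1/2}\omega_t(x),\qquad \e\sum_x\omega_t(x)^{-1}\|Z_t(x)\|_n\le C .
\end{equation}
Under hypothesis \textup{(b)} we also have $\|Z_t(x)\|_n\le C\omega_t(x)$.
\end{proposition}

\begin{proof}
For $K\ge1$ let $\Gamma:=\sup_{t,x}e^{-K\e^2t}\|Z_t(x)\|_n/\Phi_t(x)$. The number of hops across $x$ is dominated by a Poisson process of rate $\sum_k kr_k$, and $\Phi_t(x)\ge G_t^b(0)Z_0(x)$. So $\Gamma$ is finite for each fixed $\e$.

By \eqref{eq:product},
\begin{align*}
\sum_{x'}G^{2b}_{t-s}(x-x')\Phi_s(x')&\le C\Phi_t(x),\\
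\sup_{x'}G^{2b}_{t-s}(x-x')\Phi_s(x')&\le C\big(s^{-1/2}+(t-s)^{-1/2}\big)\Phi_t(x).
\end{align*}
We insert these bounds, \eqref{eq:driftkernel} and Lemma \ref{lem:mg} into \eqref{eq:duhamel} with $t_0=0$. After rescaling time by $\e^2$, we obtain
\begin{align*}
\Gamma\le{}& C+C\Gamma\sup_{T\le\tT}\Big(\int_0^T\big(S^{-1/2}+(T-S)^{-1/2}\big)e^{-2K(T-S)}dS\Big)^{1/2}\\
&+C\delta\Gamma+C\Gamma\int_0^\infty S^{-3/4}e^{-KS}dS\\
\le{}& C+C(K^{-1/4}+\delta)\Gamma ,
\end{align*}
with $C$ independent of $K$. For $K$ large and $\e$ small this gives $\Gamma\le C$.

The remaining bounds follow from the hypotheses on $Z_0$ and from
\[
G^b_t(x-x')\le G^{b/2}_t(x-x')\,\omega_t(x)\,e^{-a\e|x'|}.\qedhere
\]
\end{proof}

Multiplying the two bounds in \eqref{eq:moment} gives
\begin{equation}\label{eq:L2}
\e\sum_x\omega_t(x)^{-2}\|Z_t(x)\|_n^2\le C(\e^2t)^{-1/2}.
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:tight}]
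The moment bound is \eqref{eq:moment}. Let $t_0:=\e^{-2}T_0/2$, with $T_0=0$ in case (b). In both cases $\|Z_t(x)\|_n\le C\omega_t(x)$ for $t\ge t_0$, where $C$ may now depend on $T_0$. Write $\tZ_t=V_t+Y_t$, with $V_t:=p_{t-t_0}*\tZ_{t_0}$.

For $l\in\bbN$ and $j\le2$, \eqref{eq:kernel} implies
\begin{equation}\label{eq:kernelincr}
|\nabla^jp_t(x+l)-\nabla^jp_t(x)|\le C\varsigma_t^{-j}(l/\varsigma_t)^{1/3}\big(G^{2b}_t(x)+G^{2b}_t(x+l)\big).
\end{equation}
Indeed, one telescopes if $l\le\varsigma_t$, and uses the triangle inequality otherwise. We also have $G^{2b}_{t-s}(x-x')\omega_s(x')\le G^b_{t-s}(x-x')\omega_t(x)$. So \eqref{eq:duhamel} and Lemma \ref{lem:mg} give
\begin{align*}
\frac{\|Y_t(x+l)-Y_t(x)\|_n}{\omega_t(x)+\omega_t(x+l)}
&\le C\Big(\e l^{2/3}\int_0^ts^{-5/6}ds\Big)^{1/2}+C\delta+C\delta l^{1/3}\int_0^ts^{-11/12}ds\\
&\le C(\e l)^{1/3}.
\end{align*}
For $t'\ge t$, the difference $Y_{t'}-p_{t'-t}*Y_t$ consists of the two integrals in \eqref{eq:duhamel}, taken over $[t,t']$. Its $L^n$ norm is thus at most $C((\e^2(t'-t))^{1/4}+\delta)\,\omega_{t'}$. Averaging the spatial estimate against $p_{t'-t}$, we conclude that
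\begin{equation}\label{eq:holder}
\|Y_{t'}(x')-Y_t(x)\|_n\le C\big(\e|x'-x-v(t'-t)|+\e\varsigma_{t'-t}\big)^{1/3},
\end{equation}
as long as $\e|x-vt|$ and $\e|x'-vt'|$ stay bounded.

In case (a), \eqref{eq:kernelincr} and $V_{t'}=p_{t'-t}*V_t$ show that $V$ also satisfies \eqref{eq:holder} for $t\ge2t_0$. In case (b), the central limit theorem and \eqref{eq:kernel} show that the scaled version of $V$ converges to $P_{\alpha T}*\cZ_0$, locally uniformly on $[0,\infty)\times\bbR$.

Since $n$ is arbitrary, Kolmogorov's chaining argument now controls the modulus of continuity of $\cZ^\e$ on the grid $\e^2\bbZ\times\e\bbZ$, within any compact subset of $[T_0,\infty)\times\bbR$. On one cell of this grid, $\log\cZ^\e$ oscillates by at most $C\delta(1+\mathsf n)$, where $\mathsf n$ is Poisson with bounded mean. There are $O(\e^{-3})$ cells, so the largest oscillation tends to $0$ in probability. Tightness and the continuity of the limit points follow.
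\end{proof}

\subsection{Convergence}

For a test function $\phi$ and $F:\bbZ\to\bbR$, write
\[
(\phi,F)_t:=\e\sum_x\phi\big(\e(x-vt)\big)F(x).
\]
We use the following lemma, which is proved in Section \ref{sec:replace}.

\begin{lemma}\label{lem:replace}
Let $F^\e(\eta,\eta')$ be uniformly bounded and equicontinuous functions with $\int F^\e(\eta,\eta)\,\pi_u(d\eta)\to0$. Let $\mathsf Z:=Z^iZ^j$, or let $\mathsf Z:=Z^i$ and $j=i$. Then for $\phi\in C_c(\bbR)$ and $T>0$,
\[
\lim_{\e\to0}\bbE\Big|\e^2\int_0^{\e^{-2}T}\big(\phi,\ \mathsf Z_s(\cdot)F^\e(\tau_\cdot\eta^i_s,\tau_\cdot\eta^j_s)\big)_s\,ds\Big|=0 .
\]
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:limit}]
For $\phi\in C_c^\infty(\bbR)$ and $t=\e^{-2}T$, consider the martingale $\cN^{\e,i}_T(\phi):=\int_0^t(\phi,dM^i_s)_s$. By Lemma \ref{lem:mg}, \eqref{eq:moment} and \eqref{eq:L2}, it is bounded in every $L^n$.

Test \eqref{eq:dSHE} against $\phi(\e(x-vs))$ and sum by parts. Since $v=D_+-D_-$, the first order term coming from $H$ cancels the time derivative of the test function. Also $D_++D_-\to\alpha$. The term containing $g_1$ is $O(\delta)$ in $L^1$, by \eqref{eq:moment}. Hence
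\begin{align*}
\cN^{\e,i}_T(\phi)={}&(\phi,Z^i_t)_t-(\phi,Z^i_0)_0-\frac\alpha2\e^2\int_0^t(\phi'',Z^i_s)_s\,ds\\
&+\e^2\int_0^t\big((\phi',Z^i_s[g])_s-(\phi,Z^i_s[w])_s\big)ds+o(1),
\end{align*}
where $o(1)$ tends to $0$ in $L^1$. The second line is itself $o(1)$, by Proposition \ref{prop:corrector} and Lemma \ref{lem:replace}.

Next we compute the bracket $\langle\cN^{\e,i}(\phi_1),\cN^{\e,j}(\phi_2)\rangle_T$, which is a sum over the clocks $(y,y+k)$. By \eqref{eq:jumps} and \eqref{eq:L2}, the clocks with $|k|>K$ contribute at most $C\sum_{k>K}k^2r_k$ in $L^1$. For fixed $k$, we have $\sum_y\sup_\eta|J^f_{y,y+k}-J^1_{y,y+k}|\le C\delta^2|k|$. The argument for \eqref{eq:jumps} thus allows us to replace $J^f$ by $J^1$, at a cost $o(1)$.

After this replacement, a hop $y\to y+k$ multiplies $Z$ by $e^{2\theta\operatorname{sign}k}$ at $|k|$ consecutive points. On these points $Z$ is constant up to a factor $1+O(\delta)$. So the contribution of $k$ is
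\[
4\lambda^2k^2q_k\,\e^2\int_0^t\big(\phi_1\phi_2,\ Z^i_sZ^j_s\,a_{\frac12\to\frac12+k}(\tau_\cdot\eta^i_s)\,a_{\frac12\to\frac12+k}(\tau_\cdot\eta^j_s)\big)_s\,ds+o(1).
\]
Lemma \ref{lem:replace} replaces the product of the two indicators by $(1-u^2)/4$. Since $\sum_{k\ne0}k^2q_k=\alpha$, letting $K\to\infty$ gives
\[
\langle\cN^{\e,i}(\phi_1),\cN^{\e,j}(\phi_2)\rangle_T=\sigma^2\e^2\int_0^t(\phi_1\phi_2,Z^i_sZ^j_s)_s\,ds+o(1).
\]

By \eqref{eq:moment} and \eqref{eq:L2}, all of these quantities are uniformly integrable, and the times $s\le\e^{-2}T_0$ contribute $O(T_0^{1/2})$ to the integrals. We may therefore pass to a limit point. In the joint filtration of $(\cZ^i)_i$, the processes
\[
\cN^i_T(\phi):=\int\phi\,\cZ^i_T\,dX-\int\phi\,d\fm^i-\frac\alpha2\int_0^T\!\!\int\phi''\cZ^i_S\,dX\,dS
\]
are continuous square integrable martingales starting from $0$. Their brackets are $\sigma^2\int_0^T\int\phi_1\phi_2\cZ^i_S\cZ^j_S\,dX\,dS$. They extend to orthogonal martingale measures \cite{Wal}.

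Let $|\cZ|^2:=\sum_i(\cZ^i)^2$, let $W'$ be an independent white noise, and put
\[
W(dXdS):=\mathbf 1_{\{|\cZ|>0\}}\sum_i\frac{\cZ^i}{\sigma|\cZ|^2}\,\cN^i(dXdS)+\mathbf 1_{\{|\cZ|=0\}}W'(dXdS).
\]
The bracket of $W$ is Lebesgue measure, so $W$ is a white noise by L\'evy's theorem. The bracket of $\cN^i-\sigma\cZ^iW$ vanishes. Hence each $\cZ^i$ solves the weak form of \eqref{eq:SHE} with this $W$.

Finally, $\cZ^i$ inherits \eqref{eq:moment} and \eqref{eq:L2} by Fatou's lemma. These bounds allow us to use $P_{\alpha(T-S)}(X-\cdot)$ as a test function, by the usual approximation, and this gives \eqref{eq:mild}. They also give the moment condition stated after \eqref{eq:mild}.
\end{proof}

\section{Replacement lemma}\label{sec:replace}

We prove Lemma \ref{lem:replace} by identifying the local statistics of the spins, weighted by $Z^iZ^j$. Fix a non-negative $\varphi\in C_c^\infty((0,\infty)\times\bbR)$, and define measures on pairs of configurations by
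\[
\Pi^\e_{ij}(F):=\e^3\,\bbE\int_0^\infty\sum_x\varphi\big(\e^2t,\e(x-vt)\big)Z^i_t(x)Z^j_t(x)F(\tau_x\eta^i_t,\tau_x\eta^j_t)\,dt .
\]
Their total masses are bounded, by \eqref{eq:moment}.

We rely on two classical facts about irreducible, translation invariant exclusion processes.
\begin{enumerate}
\item[(L1)] A measure that is stationary and translation invariant is a mixture of the $\pi_z$, $z\in[-1,1]$ \cite[Theorem VIII.3.9(a)]{Lig}.
\item[(L2)] For two copies driven by the same clocks, a measure that is stationary and translation invariant is concentrated on $\{\eta\le\eta'\}\cup\{\eta'\le\eta\}$ \cite[Lemma VIII.3.2]{Lig}.
\end{enumerate}
Arguments of this kind are familiar from the hydrodynamics of attractive systems \cite{Rez}. They leave the local density undetermined, and \cite{DT} use one-block and two-blocks estimates at the corresponding step. We instead read the density off the equation for $Z^2$, in which the nonlinearity does not cancel.

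\begin{proposition}\label{prop:local}
Every weak limit point of $\Pi^\e_{ij}$ is a multiple of the law of $(\eta,\eta)$ with $\eta\sim\pi_u$.
\end{proposition}

\begin{proof}
Pass to a subsequence along which $\Pi^\e_{ij}\to\Pi_{ij}$ for all $i,j$. Since $Z(x+1)/Z(x)=1+O(\delta)$, the limits are translation invariant. Let $\cS^{(2)}$ be the generator of two symmetric processes driven by the same clocks. For local $F$, the drift of $Z^iZ^jF$ is $Z^iZ^j(\cS^{(2)}F+O(\delta))$. The time derivative of $\varphi(\e^2t,\e(x-vt))$ is $O(\delta^3)$, because $v=O(\delta)$. Integrating in time gives $\Pi_{ij}(\cS^{(2)}F)=0$, so $\Pi_{ij}$ is stationary.

Consider first $i=j$, and view $\Pi_{ii}$ as a measure on single configurations. By (L1), $\Pi_{ii}=\int\pi_z\,\varpi(dz)$ for a finite measure $\varpi$. Let $\cL'$, $U'$ and $\mu'_z$ be defined like $\cL$, $U$ and $\mu_z$, with $2\theta$ in place of $\theta$ and the same rates. These are the objects associated with $Z^2$. By \eqref{eq:Lexp}, $\cL'1=\delta(\tau-1)g'+O(\delta^2)$, where
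\[
g':=-\lambda_\e\sum_{y<0<y'}r_{y'-y}\sum_{y\le y''<y'}\eta(y''),\qquad \widehat{g'}(z)=-\alpha\lambda_\e z .
\]
Hence
\[
B^\e:=\delta^{-2}\big((\cL'+2\nu)1-\delta(U'-1)g'\big)
\]
is bounded in $\cP_{2,1}$. Integration in time gives $\Pi^\e_{ii}((\cL'+2\nu)1)=O(\delta^3)$. Summation by parts gives $\Pi^\e_{ii}((U'-1)g')=O(\delta^2)$. Thus $\Pi^\e_{ii}(B^\e)\to0$, and by equicontinuity $\Pi_{ii}(B^\e)\to0$.

On the other hand, Lemma \ref{lem:eigen} applied with $2\theta$ gives
\begin{align*}
\mu'_z(B^\e)&=\alpha\lambda_\e^2\big(-(1-z^2)+(1-u^2)+2z(u-z)\big)+O(\delta)\\
&=-\alpha\lambda_\e^2(z-u)^2+O(\delta),
\end{align*}
uniformly in $z$. By \eqref{eq:mu-symbol} the same holds for $\pi_z(B^\e)$, and by continuity it extends to $z=\pm1$. Since $\lambda\ne0$, we get $\int(z-u)^2\varpi(dz)=0$. This settles the case $i=j$.

For $i\ne j$, let $\bar\eta_l$ be the average of $\eta$ over $l$ consecutive sites. The Cauchy--Schwarz inequality, applied before taking the limit, gives
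\begin{equation}\label{eq:density}
\Pi_{ij}(|\bar\eta_l-u|)\le\Pi_{ii}\big((\bar\eta_l-u)^2\big)^{1/2}\,\Pi_{jj}(1)^{1/2}\le Cl^{-1/2},
\end{equation}
and likewise for $\eta'$. By (L2) and translation invariance,
\[
\Pi_{ij}\big(|\eta(\half)-\eta'(\half)|\big)=\Pi_{ij}\big(|\bar\eta_l-\bar\eta'_l|\big)\le Cl^{-1/2}
\]
for every $l$. So $\Pi_{ij}$ is concentrated on the diagonal. By (L1) and \eqref{eq:density}, its marginal is a multiple of $\pi_u$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:replace}]
By \eqref{eq:moment} and \eqref{eq:L2}, the expectation in the lemma is at most $C\sup|F^\e|$. By the Arzel\`a--Ascoli theorem and uniform approximation, we may thus assume that $F^\e=F$ is a fixed local function with $\int F(\eta,\eta)\pi_u(d\eta)=0$. The times $s\le\e^{-2}T_0$ contribute $O(T_0^{1/2})$, so we discard them.

For fixed $l$, we may replace $F$ by the average $F_l$ of $l$ consecutive translates, at a cost $o(1)$. This is because $\phi$ is uniformly continuous and $\mathsf Z(x+1)/\mathsf Z(x)=1+O(\delta)$.

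Choose $\varphi$ with $\varphi(S,X)\ge|\phi(X)|$ for $S\in[T_0,T]$. For either choice of $\mathsf Z$, the Cauchy--Schwarz inequality bounds what remains by $C\,\Pi^\e_{ij}(F_l^2)^{1/2}$. By Proposition \ref{prop:local}, the upper limit of this as $\e\to0$ is at most $C(T_0)l^{-1/2}$. Now let $l\to\infty$, and then $T_0\to0$.
\end{proof}

\section{Exact statistics}\label{sec:exact}

\begin{proof}[Proof of Theorem \ref{thm:step}]
Adding a constant to $h_0$ multiplies $Z$ by a constant. We choose it so that
\[
Z_0(x)=c_\e\, e^{-\theta(|x|-ux)},\qquad c_\e:=\frac{\theta(1-u^2)}{2\e}.
\]
Summing the two geometric series, and using $\theta/\e\to\infty$, shows that $\fm^\e\to\boldsymbol\delta_0$ with bounded total mass. By Theorem \ref{thm:main}(a), $\cZ^\e$ converges to the solution $\cZ$ of \eqref{eq:SHE} started from $\boldsymbol\delta_0$.

Since $\alpha\beta=\beta'^2$ and $\sigma^2\beta=\beta'$, the field $\beta'\cZ_{\beta T}(\beta'X)$ has the law of $\cZ^*$. Almost surely, $\cZ^*$ is strictly positive on $(0,\infty)\times\bbR$ \cite{Mue,MF}. We may therefore take logarithms. It remains to note that $2\lambda\e^{1/2}\beta'c_\e\to1$, and that rounding $x$ changes $\log Z$ by $O(\delta)$.
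\end{proof}

\appendix
\section{}\label{sec:app}

We first solve the Poisson equation for $d\in\{2,3\}$ particles modulo translation. A translation class of $d$-point subsets of $\bbL$ is described by its vector of gaps $\xi\in\bbN^{d-1}$. Let $|\xi|$ be the sum of the gaps. Let each particle hop by $\pm k$ at rate $r_k/2$, subject to exclusion. This induces rates $c(\xi,\xi')$ on gap vectors, with generator $\bar\cS$. The rates coming from each $k$ are symmetric, since every hop can be reversed. Put
\[
\cE(\phi,\phi'):=\frac12\sum_{\xi,\xi'}c(\xi,\xi')\big(\phi(\xi')-\phi(\xi)\big)\big(\phi'(\xi')-\phi'(\xi)\big).
\]
Let $\cE_k$ be the part of $\cE$ due to hops of length $k$, and let $\cE_{\le K}:=\sum_{k\le K}\cE_k$. Let $\cD(\phi)$ be the sum of the squared increments of $\phi$ over the nearest neighbor edges of $\bbN^{d-1}$. For some $k_0$,
\begin{equation}\label{eq:compare}
\cE_k(\phi,\phi)\le Ck^3r_k\,\cD(\phi),\qquad \cD(\phi)\le C\,\cE_{\le k_0}(\phi,\phi).
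\end{equation}
For the first bound, a hop of length $k$ changes each gap by at most $2k$. Join its endpoints by a shortest lattice path, which has at most $4k$ edges, and note that each edge is used by at most $Ck^2$ such paths. For the second bound, a lattice edge corresponds to moving an outer particle by one step. By the gcd condition, the exchange of two adjacent sites is a product of a fixed number of exchanges of nearby sites, at distances $k\le k_0$ with $r_k>0$. Each of these exchanges is an allowed hop or does nothing. Both bounds now follow from the Cauchy--Schwarz inequality.

\begin{lemma}\label{lem:gaps}
Let $(d,j,j')$ be $(2,5,3)$, $(2,3,1)$ or $(3,3,\frac14)$. Suppose that $\bar F:\bbN^{d-1}\to\bbR$ satisfies $\sum_\xi\bar F(\xi)=0$ and $\sum_\xi|\bar F(\xi)||\xi|^j\le1$. Then $\bar\cS\bar\psi=\bar F$ has a solution with $\sum_\xi|\bar\psi(\xi)||\xi|^{j'}\le C$.
\end{lemma}

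\begin{proof}
We have $|\phi(\xi)-\phi(1,\dots,1)|\le|\xi|^{1/2}\cD(\phi)^{1/2}$. By \eqref{eq:compare} and the Riesz representation theorem, there is a $\bar\psi$, unique up to a constant, with $\cD(\bar\psi)\le C$ and
\begin{equation}\label{eq:weak}
\cE(\bar\psi,\phi)=-\sum_\xi\bar F(\xi)\phi(\xi)\qquad\text{whenever }\cD(\phi)<\infty .
\end{equation}
In particular $\bar\cS\bar\psi=\bar F$. It remains to prove the decay.

\emph{Two particles.} Taking $\phi=\mathbf 1_{\{\xi>l\}}$ in \eqref{eq:weak} gives
\[
\sum_{l'}\mathsf M_{ll'}\nabla\bar\psi(l')=-\sum_{\xi>l}\bar F(\xi),\qquad
\mathsf M_{ll'}:=\sum_{\xi\le l\wedge l',\ \xi'>l\vee l'}c(\xi,\xi').
\]
The symmetric matrix $\mathsf M$ satisfies $\langle\nabla\phi,\mathsf M\nabla\phi\rangle=\cE(\phi,\phi)$. By \eqref{eq:compare} it is bounded and invertible on $\ell^2(\bbN)$. Moreover
\[
\mathsf M_{ll'}\le C\sum_{k>|l-l'|}kr_k\le C(1+|l-l'|)^{-7}.
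\]
Jaffard's theorem \cite{Jaf} states that if a matrix is invertible on $\ell^2(\bbZ)$ and its entries are $O((1+|l-l'|)^{-s})$ for some $s>1$, then so are the entries of its inverse. We apply it with $s=7$, after extending $\mathsf M$ by the identity. Since $j-1\le4$, it shows that $\mathsf M^{-1}$ is bounded on $\ell^1$ with weight $l^{j-1}$. Hence $\sum_ll^{j-1}|\nabla\bar\psi(l)|\le C$. Normalizing $\bar\psi$ to vanish at infinity, we obtain $\sum_\xi\xi^{j-2}|\bar\psi(\xi)|\le C$.

\emph{Three particles.} Let $E(R)$ be the part of $\cD(\bar\psi)$ coming from edges within $\{|\xi|\ge R\}$. We shall prove that
\begin{equation}\label{eq:decay}
E(R)\le CR^{-5}.
\end{equation}

\emph{Step 1: truncation.} Suppose that $\cD(\phi)<\infty$ and that $\phi$ vanishes on $\{|\xi|\le R\}$, where $R\ge2$. The right side of \eqref{eq:weak} is then at most $R^{-5/2}\cD(\phi)^{1/2}$ in absolute value. Also $\sum_{k>\sqrt R}k^3r_k\le CR^{-5/2}$ by \eqref{eq:assump}. So \eqref{eq:compare} gives
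\begin{equation}\label{eq:trunc}
|\cE_{\le\sqrt R}(\bar\psi,\phi)|\le CR^{-5/2}\cD(\phi)^{1/2}.
\end{equation}

\emph{Step 2: a Caccioppoli inequality.} For all large $L$ and every constant $c_*$,
\begin{equation}\label{eq:cacc}
E(3L)\le C(I+L^{-5}),\qquad I:=L^{-2}\sum_{L\le|\xi|\le4L}(\bar\psi(\xi)-c_*)^2 .
\end{equation}
To prove this, put $\phi:=\bar\psi-c_*$. Let $\chi$ be $0$ for $|\xi|\le2L$, be $1$ for $|\xi|\ge3L$, and be linear in $|\xi|$ in between. With primes denoting values at $\xi'$,
\[
(\chi'\phi'-\chi\phi)^2=(\phi'-\phi)(\chi'^2\phi'-\chi^2\phi)+\phi\phi'(\chi'-\chi)^2 .
\]
Sum this over the hops of length at most $\sqrt L$, weighted by their rates. The last term contributes at most $CI$. By \eqref{eq:compare} and \eqref{eq:trunc},
\[
\cD(\chi\phi)\le CL^{-5/2}\cD(\chi^2\phi)^{1/2}+CI .
\]
Since $\cD(\chi^2\phi)\le C\cD(\chi\phi)+CI$ and $E(3L)\le\cD(\chi\phi)<\infty$, we obtain \eqref{eq:cacc}.

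\emph{Step 3: compactness.} We claim that there are $K>1$ and $C$, independent of $\bar F$, such that
\begin{equation}\label{eq:onestep}
E(KR)\le K^{-11/2}E(R)+CR^{-5},\qquad R\ge2 .
\end{equation}
Iterating \eqref{eq:onestep} gives \eqref{eq:decay}. Fix a large $K$ and suppose that no $C$ works. Then there are solutions $\bar\psi_n$, with energies $E_n$, and radii $R_n$ such that
\begin{equation}\label{eq:contra}
E_n(KR_n)>K^{-11/2}E_n(R_n)+nR_n^{-5}.
\end{equation}
Put $\mathsf E_n:=E_n(R_n)$. Then $nR_n^{-5}\le\mathsf E_n\le C$, so $R_n\to\infty$.

Let $\Omega:=\{X\in(0,\infty)^2:X_1+X_2>2\}$. Let $V_n$ be the bilinear interpolation of the function that equals $\mathsf E_n^{-1/2}(\bar\psi_n(\xi)-c_n)$ at the point $(\xi-(1,1))/R_n$. Here $c_n$ is chosen so that $V_n$ has mean zero on $\Omega\cap\{X_1+X_2<3\}$. We have $\int_\Omega|\nabla V_n|^2\le C$, with $C$ independent of $K$. By the Poincar\'e inequality and Rellich's theorem, a subsequence converges to some $V$, weakly in $H^1$ and strongly in $L^2$ on every bounded part of $\Omega$.

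Let $\phi\in C_c^\infty(\bbR^2)$ be supported in $\{X_1+X_2>2\}$. It need not vanish on the axes. Put $\phi_n(\xi):=\phi(\xi/R_n)$, so that $\cD(\phi_n)$ is bounded. By \eqref{eq:trunc},
\[
\mathsf E_n^{-1/2}\,\cE_{\le\sqrt{R_n}}(\bar\psi_n,\phi_n)\to0 .
\]
We compute this limit term by term. For large $n$, the lattice paths of the hops that contribute lie in $\{|\xi|\ge R_n\}$. So the proof of \eqref{eq:compare} bounds the $k$-th term by $C(\phi)k^3r_k$, which is summable. Now fix $k$ and a small $\varrho>0$. By the Cauchy--Schwarz inequality, the hops starting within distance $\varrho R_n$ of the axes contribute $O(\varrho^{1/2})$. For the other hops, no particle meets or passes another. They are therefore the steps $\pm ke_i$, with
\[
e_1=(-1,0),\qquad e_2=(1,-1),\qquad e_3=(0,1),
\]
and the corresponding difference quotients of $V_n$ converge weakly to $\pm ke_i\cdot\nabla V$. Letting $n\to\infty$ and then $\varrho\to0$, and summing over $k$, we find
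\[
\frac\alpha2\int_\Omega\sum_{i=1}^3(e_i\cdot\nabla V)(e_i\cdot\nabla\phi)\,dX=0 .
\]

Identify the quadrant, through the gaps, with the wedge $\{y_1<y_2<y_3\}$ in the Euclidean plane $\{y\in\bbR^3:y_1+y_2+y_3=0\}$. This wedge has angle $\pi/3$. The derivative $e_i\cdot\nabla$ becomes $\partial_{y_i}$, so the form above becomes a multiple of the standard Dirichlet form. Thus $V$ is weakly harmonic, with Neumann conditions on the two walls. By even reflection it extends to a harmonic function outside a fixed disc. The extension has Dirichlet integral at most $C$ and is invariant under rotation by $2\pi/3$.

In the angular Fourier expansion of $V$, finite energy excludes the logarithm and the growing modes. The rotation invariance excludes the modes of order $1$ and $2$. So there is a constant $V_\infty$ with
\[
|V(X)-V_\infty|\le C|X|^{-3}\qquad\text{for }|X|\ge C,
\]
where $C$ does not depend on $K$. Apply \eqref{eq:cacc} with $L=KR_n/3$ and $c_*=c_n+\mathsf E_n^{1/2}V_\infty$. The strong $L^2$ convergence gives
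\[
\limsup_{n\to\infty}\frac{E_n(KR_n)}{\mathsf E_n}\le CK^{-2}\int_{\Omega\cap\{K/4\le X_1+X_2\le2K\}}(V-V_\infty)^2\,dX\le CK^{-6}.
\]
For large $K$ this contradicts \eqref{eq:contra}. Hence \eqref{eq:onestep} and \eqref{eq:decay} hold.

\emph{Step 4: summability.} By \eqref{eq:decay} and the Cauchy--Schwarz inequality on dyadic shells,
\[
\sum_{\xi\sim\xi'}|\bar\psi(\xi')-\bar\psi(\xi)|\,|\xi|^{5/4}\le C\sum_{l\ge0}2^{5l/4}\,2^{l}\,2^{-5l/2}\le C,
\]
where the first sum runs over nearest neighbors. So $\bar\psi$ has a limit along each horizontal line. These limits agree, because the vertical increments tend to $0$. Subtract the common limit. Then $|\bar\psi(\xi)|$ is at most the sum of the absolute horizontal increments to the right of $\xi$. Summing over $\xi$ gives $\sum_\xi|\bar\psi(\xi)||\xi|^{1/4}\le C$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:poisson}]
The condition $\widehat F\equiv0$ says that the coefficients of each degree sum to zero. We may thus assume that $F$ is homogeneous of degree $d\in\{1,2,3\}$. Call a set normalized if its leftmost point is $\frac12$, and let $A^\circ$ be the normalized translate of $A$. Let $\bar F$ be the function on translation classes obtained by summing $F_A$ over each class.

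If $d=1$, then $\bar F=0$ and we put $\psi:=0$. Otherwise we take $\bar\psi$ from Lemma \ref{lem:gaps}, and let $\psi$ have the coefficient $\bar\psi(\xi)$ on the normalized set with gaps $\xi$, and no other terms. Then $|\psi|_{j'}\le C|F|_j$. We have
\[
\cS\eta_A=\frac12\sum_{y\in A,\,y'\notin A}r_{|y'-y|}\big(\eta_{(A\setminus\{y\})\cup\{y'\}}-\eta_A\big).
\]
Since the rates $c(\xi,\xi')$ are symmetric, the class sums of $\cS\psi$ are $\bar\cS\bar\psi=\bar F$. So $F':=F-\cS\psi$ has vanishing class sums, and
\[
F'=\sum_AF'_A(\eta_A-\eta_{A^\circ}).
\]
Each difference $\eta_A-\eta_{A^\circ}$ is $(\tau-1)$ applied to a signed sum of $|\min A-\frac12|$ translates of $\eta_A$, lying between $A$ and $A^\circ$. Hence $F'=(\tau-1)g_0$, with
\[
|g_0|_{j'}\le C\sum_A|F'_A|\,\big|\min A-\half\big|\,\langle A\rangle^{j'}\le C|F|_{j'+1}+C|\psi|_{j'}\sum_kk^{1+j'}r_k .
\]
The last step uses that a hop of length $k$ moves the leftmost point by at most $k$. The lemma follows with $g:=g_0+\frac\alpha2(1-\tau^{-1})\psi$.
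\end{proof}

We end with the heat kernel bounds. The first is of the same type as those in \cite[Appendix A]{DT}.

\begin{lemma}
For every $b>0$, $0\le s\le t$, $j\in\{0,1,2,3\}$ and $x,x'\in\bbZ$,
\begin{align}
|\nabla^jp_t(x)|&\le C(b)\,\varsigma_t^{-j}G^b_t(x),\label{eq:kernel}\\
G^{2b}_{t-s}(x)G^b_s(x')&\le2\,G^b_t(x+x')\big(G^b_{t-s}(x)+G_s^{b/2}(x')\big).\label{eq:product}
\end{align}
\end{lemma}

\begin{proof}
For any real $\varrho$, Fourier inversion gives
\[
p_t(x)=\frac1{2\pi}\int_{-\pi}^\pi\exp\Big(-x(\varrho+\mathrm i\vartheta)+tD_+(e^{\varrho+\mathrm i\vartheta}-1)+tD_-(e^{-\varrho-\mathrm i\vartheta}-1)\Big)d\vartheta .
\]
Take $\varrho:=b\operatorname{sign}(x-vt)/\varsigma_t$. Since $D_\pm\to\alpha/2$, the real part of the exponent is at most $-\varrho(x-vt)+Ct\varrho^2-C^{-1}t\vartheta^2$. Each $\nabla$ multiplies the integrand by a factor bounded by $C(|\varrho|+|\vartheta|)$. Integrating in $\vartheta$ gives \eqref{eq:kernel}.

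For \eqref{eq:product}, use $|x+x'-vt|\le|x-v(t-s)|+|x'-vs|$ and $\varsigma_s,\varsigma_{t-s}\le\varsigma_t$. If $\varsigma_s\ge\varsigma_t/2$, the left side is at most $2G_t^b(x+x')G^b_{t-s}(x)$. Otherwise $\varsigma_{t-s}\ge\varsigma_t/2$ and $\varsigma_s^{-1}\ge\varsigma_t^{-1}+(2\varsigma_s)^{-1}$, so the left side is at most $2G^b_t(x+x')G_s^{b/2}(x')$.
\end{proof}

\end{document}
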